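\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{exs}[theorem]{Examples}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}
\title{Nonlinear maximal hypoellipticity and applications}
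\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Helffer-Nourrigat criterion to nonlinear equations. A sufficiently differentiable solution of any smooth nonlinear system is smooth if the linearized system satisfies Rockland's condition on the Helffer-Nourrigat cone, for vector fields which may depend on the solution. When the system is written in terms of these vector fields, it is enough that the derivatives in the equation and the brackets in H\"ormander's condition be H\"older continuous in the intrinsic sense. The vector fields need not be Lipschitz. Applications include Schauder regularity of arbitrary order for rough vector fields, and smoothness of hypersurfaces with prescribed Levi curvatures.

The proof is a blow-up argument on the space of horizontal curves.
\end{abstract}
\tableofcontents

\section*{Introduction}
Consider a smooth system of nonlinear equations
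\begin{equation}\label{eq:general}
F\big(x,(\partial^\beta u)_{|\beta|\le m}\big)=0
\end{equation}
on an open set $\Omega\subseteq\R^n$, and let $D_u$ be its linearization at a solution $u$. If $D_u$ is elliptic and $u$ is of class $C^{m,\alpha}$, then $u$ is smooth by Schauder's estimates. For linear equations, Helffer and Nourrigat conjectured that ellipticity can be replaced by a much weaker condition, which we now recall.

Let $X_1,\dots,X_d$ be real vector fields on $\Omega$ with weights $w_1,\dots,w_d\in\{1,\dots,r\}$. For a word $\gamma=j_1\cdots j_l$, put $X^\gamma=X_{j_1}\cdots X_{j_l}$ and $|\gamma|=w_{j_1}+\dots+w_{j_l}$. Let $\g_r$ be the quotient of the free Lie algebra on $Y_1,\dots,Y_d$ by the brackets of weight $>r$, and let $\delta_t$ be its dilations, $\delta_tY_j=t^{w_j}Y_j$. Let $\lambda_y:\g_r\to\R^n$ send a bracket of the $Y_j$ of weight $\le r$ to the value at $y$ of the same bracket of the $X_j$. \emph{H\"ormander's condition} at $x_0$ says that $\lambda_{x_0}$ is onto. The \emph{Helffer-Nourrigat cone} is
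\[
\Gamma_{x_0}=\Big\{\lim_{k\to\infty}\xi_k\circ\lambda_{y_k}\circ\delta_{t_k}\ :\ y_k\to x_0,\ t_k\to0^+,\ \xi_k\in(\R^n)^*\Big\}\subseteq\g_r^*.
\]
It is closed and invariant under dilations. Let $\pi_l$ be the irreducible unitary representation attached to $l\in\g_r^*$ by the orbit method. An expression $P=\sum_{|\gamma|=m}P_\gamma Y^\gamma$ with matrix coefficients satisfies \emph{Rockland's condition at $x_0$} if $\pi_l(P)$ is injective on smooth vectors for all $l\in\Gamma_{x_0}\setminus\{0\}$. The principal part at $x_0$ of $D=\sum_{|\gamma|\le m}a_\gamma X^\gamma$ is $\sum_{|\gamma|=m}a_\gamma(x_0)Y^\gamma$.

Necessity in the following theorem is due to Helffer and Nourrigat, and sufficiency to Androulidakis, Mohsen and Yuncken.

\begin{theorem*}[\cite{HN85,AMY22}]
Suppose that the $X_j$ and $a_\gamma$ are smooth and that H\"ormander's condition holds everywhere. Then $D$ is maximally hypoelliptic if and only if its principal part satisfies Rockland's condition at every point.
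\end{theorem*}

Mohsen \cite{Moh26b} proved the microlocal version, using his abstract theorem on $C^*$-algebras of Type I \cite{Moh26a}. These proofs build a pseudo-differential calculus from the flows of the $X_j$, which must be smooth. In a nonlinear problem the vector fields are made from the solution, so their smoothness is part of what has to be proved. We show that the criterion nevertheless applies.

\begin{thmx}\label{thm:A}
Let $u$ solve \eqref{eq:general}. Suppose that $D_u=\sum_{|\gamma|\le m}a_\gamma X^\gamma$, and that H\"ormander's and Rockland's conditions hold at every point. If $u$, the $X_j$ and the $a_\gamma$ are of class $C^{(r+2)(m+2)}$, then $u\in C^\infty(\Omega)$.
\end{thmx}

Nothing is assumed here about the form of $F$, or about how the $X_j$ depend on $u$. If the equation is itself written with the vector fields, we reach the natural threshold. For continuous vector fields and non-integer $\sigma>0$, let $\Lambda^\sigma$ be the space of functions with a Taylor expansion of order $\sigma$ along horizontal curves (Definition~\ref{dfn:holder}). Such a function has continuous derivatives $X^\gamma f$ for $|\gamma|<\sigma$. The maps $\lambda_y$ are defined as soon as the identity map $x$ of $\Omega$ belongs to $\Lambda^\tau$ for some $\tau>r$.

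By the principal part at $x_0$ of an equation $F(a,(X^\gamma u)_{|\gamma|\le m})=0$ we mean $\sum_{|\gamma|=m}(\partial_\gamma F)Y^\gamma$. Here $\partial_\gamma F$ is the derivative of $F$ in the argument $X^\gamma u$, evaluated along the solution at $x_0$.

\begin{thmx}\label{thm:B}
Let $\kappa\ge0$ be an integer and $\sigma>\max(m,r-\kappa)$. Let the continuous vector fields $X_j$ and the function $u\in\Lambda^\sigma$ satisfy
\begin{equation}\label{eq:intrinsic}
X_j=b_j\big(x,(X^\gamma u)_{|\gamma|\le w_j-\kappa}\big),\qquad F\big(x,(X^\gamma u)_{|\gamma|\le m}\big)=0,
\end{equation}
with $b_j$ and $F$ smooth. Then $x\in\Lambda^{\sigma+\kappa}$. Suppose that H\"ormander's and Rockland's conditions hold at $x_0$, and, if $\kappa=0$, that $du(x_0)=0$. Then for every $k$, $u$ is of class $C^k$ near $x_0$.

In particular, if $\kappa\ge1$ and the two conditions hold at every point, then $u\in C^\infty(\Omega)$.
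\end{thmx}

The inequality $\sigma>m$ gives a meaning to the equation, and $\sigma+\kappa>r$ gives a meaning to the brackets. Both theorems rest on a Schauder theory for rough vector fields.

\begin{thmx}\label{thm:C}
Suppose that $x\in\Lambda^\tau$ with $\tau>r$, and let $m<\sigma_0<\sigma\le\tau$. Let $u\in\Lambda^{\sigma_0}$ solve $F(a,(X^\gamma u)_{|\gamma|\le m})=0$, where $F$ is smooth and $a\in\Lambda^{\sigma-m}$. If H\"ormander's and Rockland's conditions hold at $x_0$, then $u\in\Lambda^\sigma$ near $x_0$.
\end{thmx}

This includes the linear equation $\sum a_\gamma X^\gamma u=f$ with $a_\gamma,f\in\Lambda^{\sigma-m}$. The hypothesis on $x$ holds with $\tau=r+\alpha$ for vector fields of class $C^{r-1,\alpha}$. It also allows vector fields which are not Lipschitz and whose integral curves are not unique.

Let us compare with earlier work. Street \cite{Str23} developed the regularity theory of fully nonlinear equations for a \emph{fixed} family of smooth vector fields. With \cite{AMY22}, it covers the case of Theorem~\ref{thm:B} where $b_j$ depends only on $x$. Xu \cite{Xu85} obtained results like Theorem~\ref{thm:A} by paradifferential calculus, notably for second order equations with non-negative characteristic form, where he needs fewer derivatives than we do. At the natural threshold, vector fields which depend on the solution have been treated for particular second order equations by Citti's freezing method \cite{Cit96,CM01,CPP01,ML04}. For sums of squares of nonsmooth vector fields, a solution with H\"older continuous second derivatives is constructed in \cite{BBMP17}, with one more derivative on the coefficients than in Theorem~\ref{thm:C}. We know of no earlier criterion for equations of arbitrary order with rough or solution-dependent vector fields. Our results start from classical solutions. The passage from weak to classical solutions, as in \cite{CLM02}, is a different problem which we do not treat.

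We now explain the proof. It follows Simon's method \cite{Sim97}, which derives Schauder estimates from a Liouville theorem by rescaling. Since the vector fields have no flows, there are no exponential coordinates in which to rescale. We therefore regard $u$ as a function of a horizontal curve, through its end point, and compare it with linear combinations of iterated integrals, as in the theory of rough paths \cite{Gub04,Dav08}.

Two facts make this work. First, two curves of size $t$ with the same iterated integrals end at Euclidean distance $O(t^\tau)$ from each other. They can then be joined by a curve of size $O(t^{\tau/r})$, which is negligible at scale $t$ because $\tau>r$. So the rescaled functions converge to a function on a free nilpotent group. Second, adding a closed loop does not change an end point. So the limit is invariant, modulo polynomials, under the subgroup formed by the rescaled loops. The representations detected by this subgroup lie in $\Gamma_{x_0}$. For smooth vector fields, such subgroups are the ones which describe tangent cones in \cite{Moh}.

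No calculus on $\Omega$ is needed. Everything we use from representation theory is stated in Theorem~\ref{thm:known}.

\section{Rough vector fields and maximal hypoellipticity}
The following conventions are in force throughout.
\begin{itemize}
\item For $M\ge r$, $\g_M$ is defined like $\g_r$, and $G_M$ is its simply connected group. Elements of $\g_M$ are left-invariant vector fields. The degree of a polynomial on $G_M$ is its weighted degree.
\item The norm $\|\cdot\|$ on $\g_M$ is Euclidean, with orthogonal layers. As a vector space, $\g_r$ is the sum of the first $r$ layers of $\g_M$. We extend $\lambda_y$ and the elements of $\g_r^*$ by zero on the other layers.
\item Functions may be vector valued, and $F$ need not have as many components as $u$.
\item Exponents of the spaces $\Lambda$ are positive non-integers. Implicit constants are locally uniform on $\Omega$.
\end{itemize}

\paragraph{A Liouville theorem:}
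Let $G=G_M$, and let $\cS_0$ be the space of Schwartz functions on $G$ all of whose moments vanish. Put $\hat\varphi(\pi)=\int\varphi(g)\pi(g)^*dg$. Let $\cK^k$ be the space of operators on $\cS_0$ which are homogeneous of degree $k$ and are given by right convolution with a tempered distribution which is smooth away from the identity.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \cite{CGGP92} The spaces $\cK^k$ form a graded $*$-algebra which contains the homogeneous left-invariant differential operators. Each non-trivial irreducible unitary representation $\pi$ induces a $*$-representation of this algebra on the smooth vectors $C^\infty(\pi)$, and $\widehat{A\varphi}(\pi)=\pi(A)\hat\varphi(\pi)$.
\item \cite{HN79,Glo91,CGGP92} If $A\in\cK^k$ and $\pi(A)$ is injective on $C^\infty(\pi)$ for all such $\pi$, then $A$ has a left inverse in $\cK^{-k}$.
\item \cite{Heb98} Let $\Gamma\subseteq\g_M^*$ be closed and invariant under dilations and the coadjoint action, and let $k>0$. There is $R\in\cK^k$ such that, for $l\ne0$, $\pi_l(R)$ is zero if $l\in\Gamma$ and injective on $C^\infty(\pi_l)$ if $l\notin\Gamma$.
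\item \cite{CGG87} If $\h\subseteq\g_M$ is a subalgebra, then $L^2(\exp\h\backslash G)$ is a direct integral of representations $\pi_l$ with $l\in\h^\perp$.
\end{enumerate}
\end{theorem}

A proof of Part 2 by $C^*$-algebras of Type I is given in \cite[Section 2]{Moh26a}. Parts 2 and 3 were already combined in \cite{AMY22}. For $\h=0$, the next result is essentially Geller's theorem \cite{Gel83}.

\begin{prop}\label{prop:liouville}
Let $\h\subseteq\g_M$ be a subalgebra. Let $\Gamma\subseteq\g_M^*$ be closed and invariant under dilations, with $(\Ad_g\h)^\perp\subseteq\Gamma$ for all $g\in G$. Let $P=\sum_{|\gamma|=m}P_\gamma Y^\gamma$ be such that $\pi_l(P)$ is injective on smooth vectors for $l\in\Gamma\setminus\{0\}$. Let $v$ be a continuous function of polynomial growth on $G$. Suppose that $Pv$ is a polynomial, and that $v(h\,\cdot)-v$ is a polynomial of degree $\le N$ for all $h\in\exp\h$. Then $v$ is a polynomial.
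\end{prop}
\begin{proof}
After replacing $\Gamma$ by $\bigcap_g\Ad_g^*\Gamma$, we can apply Theorem~\ref{thm:known}.3 with $k=m$. Put $A=P^*P+R^*R\,\mathrm{Id}$. For every non-trivial irreducible $\pi$, we have $\langle\xi,\pi(A)\xi\rangle>0$ for all non-zero smooth $\xi$. A self-adjoint matrix over $\cK^{2m}$ with this property is invertible. Indeed, its first diagonal entry is self-adjoint and left invertible by Theorem~\ref{thm:known}.2, hence invertible. The Schur complement of this entry is a smaller matrix with the same property, and we conclude by induction.

Call $\theta\in\cS_0$ negligible if $\hat\theta(\pi_l)=0$ for all $l\in\Gamma$. The operators of $\cK^k$ preserve negligible functions. If $\theta$ is negligible, then
\[
\langle\theta,w\rangle:=\int\bar\theta\,w=0
\]
for every tempered distribution $w$ which is invariant under left translation by $\exp\h$. For $w\in C_c(\exp\h\backslash G)$, this holds because $\bar\theta$ acts by zero on $L^2(\exp\h\backslash G)$, by Theorem~\ref{thm:known}.4. It extends to continuous $w$ of polynomial growth by dominated convergence, and to all $w$ by convolving on the right with an approximate identity.

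Let $K>N$ be a common multiple of the weights, $D_j=Y_j^{K/w_j}$ and $\Delta=\sum_jD_j^*D_j$. A smooth vector killed by $\pi(\Delta)$ is killed by every $\pi(Y_j)$, so it is invariant. Hence $\Delta$ is invertible. Each $D_jv$ is invariant under $\exp\h$, because $D_j$ commutes with left translations and kills polynomials of degree $\le N$. So for negligible $\theta$,
\[
\langle\theta,v\rangle=\sum_j\langle D_j\Delta^{-1}\theta,D_jv\rangle=0 .
\]
Any $\varphi\in\cS_0$ can be written as $P^*P\psi+R^*R\psi$ with $\psi\in\cS_0$. The second term is negligible, and $\langle P^*P\psi,v\rangle=\langle P\psi,Pv\rangle=0$ because $Pv$ is a polynomial. Thus $v$ annihilates $\cS_0$, so it is a polynomial.
\end{proof}

\paragraph{Horizontal curves:}
From now on the $X_j$ are only assumed continuous. A control is a function $h\in L^1([0,1],\R^d)$, and its size is $\sum_j\|h_j\|_{L^1}^{1/w_j}$. A horizontal curve is an absolutely continuous $c:[0,1]\to\Omega$, together with a control such that $\dot c=\sum_jh_jX_j(c)$. We write $|c|$ for the size of the control. Curves can be reversed and concatenated, with $|cc'|\le|c|+|c'|$, and a small curve has Euclidean diameter $O(|c|)$. By Peano's theorem, every small control is realized by at least one curve from any given point.

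The signature $S(c)\in G_M$ is the value at time $1$ of the solution of $\dot g=\sum_jh_jY_j(g)$, $g(0)=e$. It satisfies $S(cc')=S(c)S(c')$. Let $|g|$ be the infimum of the sizes of the controls with signature $g$. By Chow's theorem and homogeneity, $|\exp Z|$ is comparable to $\sum_i\|Z_i\|^{1/i}$, where $Z_i$ is the component of $Z$ of weight $i$.

For $\gamma=j_1\cdots j_l$, let
\[
S^\gamma(c)=\int_{0<s_1<\dots<s_l<1}h_{j_1}(s_1)\cdots h_{j_l}(s_l)\,ds,
\]
and let $\cP_N$ be the span of the $S^\gamma$ with $|\gamma|\le N$. If $M\ge N$, then $\cP_N$ is exactly the space of functions $p(S(c))$ with $p$ a polynomial of degree $\le N$ on $G_M$. The $S^\gamma$ form a basis, and the coefficient of $S^\gamma$ in $p$ is $p_\gamma=Y^\gamma p(e)$, see \cite{Reu93}. We write $p(c)$ for $p(S(c))$. The coefficient of $S^\gamma$ in $c'\mapsto p(cc')$ is $(Y^\gamma p)(c)$. By scaling and finite dimensionality,
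\begin{equation}\label{eq:norms}
\sup_{|c|\le t}|p(c)|\asymp\sum_{|\gamma|\le N}t^{|\gamma|}|p_\gamma|,\qquad p\in\cP_N,
\end{equation}
where the supremum is over the curves from a given point and $t$ is small.

\paragraph{H\"older spaces:}
\begin{dfn}\label{dfn:holder}
A function $f$ belongs to $\Lambda^\sigma$ if there is a continuous map $y\mapsto T_yf\in\cP_{\lfloor\sigma\rfloor}$ such that, locally uniformly in $y$,
\[
f(c(1))=T_yf(c)+O(|c|^\sigma)
\]
for all small horizontal curves $c$ starting at $y$. By \eqref{eq:norms}, $T_yf$ is unique. We denote its coefficients by $X^\gamma f(y)$.
\end{dfn}

The spaces $\Lambda^\sigma$ decrease as $\sigma$ increases. If the $X_j$ are $C^{k-1,\alpha}$ and $f$ is $C^{k,\alpha}$, then iterating the fundamental theorem of calculus shows that $f\in\Lambda^{k+\alpha}$ and that $X^\gamma f$ has its usual meaning.

\begin{prop}\label{prop:calculus}
\begin{enumerate}
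\item If $f\in\Lambda^\sigma$ and $|\gamma|<\sigma$, then $X^\gamma f\in\Lambda^{\sigma-|\gamma|}$.
\item A smooth function of finitely many elements of $\Lambda^\sigma$ belongs to $\Lambda^\sigma$.
\item If the components of $X_j$ belong to $\Lambda^{\tau-w_j}$ whenever $w_j<\tau$, then $x\in\Lambda^\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $c$ go from $y$ to $z$. On curves $c'$ from $z$ with $|c'|\le|c|$, the polynomials $T_zf(c')$ and $T_yf(cc')$ both equal $f(c'(1))+O(|c|^\sigma)$. By \eqref{eq:norms},
\begin{equation}\label{eq:shift}
X^\gamma f(z)=(Y^\gamma T_yf)(c)+O(|c|^{\sigma-|\gamma|}).
\end{equation}
This gives Part 1. For Part 2, expand the smooth function by Taylor's formula and discard the terms of degree $>\sigma$. For Part 3, insert the expansion of $X_j(c(s))$ in
\begin{equation}\label{eq:endpoint}
c(1)=y+\sum_j\int_0^1h_j(s)X_j(c(s))\,ds,
\end{equation}
and use $\|h_j\|_{L^1}\le|c|^{w_j}$ and $\int_0^1h_j(s)S^\gamma(c|_{[0,s]})\,ds=S^{\gamma j}(c)$.
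\end{proof}

The next lemma is a form of Marchaud's inequality.

\begin{lem}\label{lem:marchaud}
Let $\sigma<N+1$ and let $t$ be small. Let $f$ be a function on the set of curves from $z$ of size $\le t$, with $|f|\le At^\sigma$. Suppose that for each $s\le t$ there is $p\in\cP_N$ with $|f(c)-p(c)|\le As^\sigma$ for $|c|\le s$. Then there is $T\in\cP_{\lfloor\sigma\rfloor}$ such that
\[
|T_\gamma|\le CAt^{\sigma-|\gamma|},\qquad|f(c)-T(c)|\le CA|c|^\sigma,
\]
where $C$ does not depend on $f$, $z$, $t$ or $A$.
\end{lem}
\begin{proof}
Let $p^j$ be the polynomial for $s_j=2^{-j}t$, with $p^0=0$. By \eqref{eq:norms}, $p^{j+1}_\gamma-p^j_\gamma=O(As_j^{\sigma-|\gamma|})$. If $|\gamma|<\sigma$, then $p^j_\gamma$ has a limit $T_\gamma$, and $T_\gamma-p^j_\gamma=O(As_j^{\sigma-|\gamma|})$. If $|\gamma|>\sigma$, then $p^j_\gamma=O(As_j^{\sigma-|\gamma|})$. Hence $T-p^j=O(As_j^\sigma)$ on curves of size $\le s_j$, and the lemma follows.
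\end{proof}

\paragraph{Joining two points:}
For the rest of this section we suppose that $x\in\Lambda^\tau$ with $\tau>r$. Fix $\alpha\in(0,1)$ with $r+\alpha\le\tau$, and let $E_y\in\cP_r$ be the Taylor polynomial of $x$ as an element of $\Lambda^{r+\alpha}$. Thus
\begin{equation}\label{eq:E}
c(1)=E_y(S(c))+O(|c|^{r+\alpha}),\qquad E_y(\exp Z)=y+\lambda_y(Z)+O(\|Z\|^2),
\end{equation}
where $\lambda_y(Z):=ZE_y(e)$. For vector fields of class $C^{r-1,\alpha}$, this is the map $\lambda_y$ of the introduction.

We also suppose that $\lambda_{x_0}$ is onto. For $y$ near $x_0$, $\rho_y=\lambda_y^T(\lambda_y\lambda_y^T)^{-1}$ is then a right inverse of $\lambda_y$ with values in $\g_r$. The next statement is a version of Chow's theorem; compare \cite{BBP13,MM12}.

\begin{prop}\label{prop:join}
Fix $M\ge r$. Let $y,z$ be near $x_0$ and $\eta=|z-y|$. There is a horizontal curve $c$ from $y$ to $z$ with $|c|=O(\eta^{1/r})$ and $\log S(c)=\rho_y(z-y)+O(\eta^{1+\alpha/r})$ in $\g_M$.
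\end{prop}
\begin{proof}
Let $Z_0=\rho_y(z-y)$. Follow from $y$ a curve with signature $\exp Z_0$ and size $O(\eta^{1/r})$. By \eqref{eq:E}, its end point $y_1$ satisfies $|z-y_1|=O(\eta^{1+\alpha/r})$, which is at most $\eta/2$. Repeat from $y_1$, and so on. The sizes are summable, so the infinite concatenation is a horizontal curve from $y$ to $z$ of size $O(\eta^{1/r})$. Its signature is $\exp Z_0\exp Z_1\cdots$, and $\sum_{j\ge1}\|Z_j\|=O(\eta^{1+\alpha/r})$.
\end{proof}

For a continuous function $f$, put
\[
\omega_N(f;y,t)=\min_{p\in\cP_N}\ \sup\big\{|f(c(1))-p(c)|:c(0)=y,\ |c|\le t\big\}.
\]

\begin{cor}\label{cor:embed}
The following hold near $x_0$.
\begin{enumerate}
\item Elements of $\Lambda^\sigma$ are H\"older continuous with exponent $\min(1,\sigma/r)$.
\item If $x$ and $f$ belong to $\Lambda^\sigma$ with $\sigma>kr$, then $f$ is of class $C^k$.
\item If $f$ is continuous and $\omega_{\lfloor\sigma\rfloor}(f;y,t)\le Ct^\sigma$ for all $y$ near $x_0$ and all small $t$, then $f\in\Lambda^\sigma$.
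\end{enumerate}
\end{cor}
\begin{proof}
Expand $f\in\Lambda^\sigma$ along the curve of Proposition~\ref{prop:join}, with $M\ge\sigma$. This gives
\[
f(z)=f(y)+\big(\rho_y(z-y)\,T_yf\big)(e)+O(\eta^{1+\alpha/r}+\eta^{\sigma/r}),
\]
and Part 1 follows. If $\sigma>r$, then $f$ is differentiable, and $df$ is a smooth function of the $X^\gamma x$ and $X^\gamma f$ with $|\gamma|\le r$. So $df\in\Lambda^{\sigma-r}$ when $x\in\Lambda^\sigma$, and Part 2 follows by induction.

In Part 3, Lemma~\ref{lem:marchaud} provides Taylor polynomials with bounded coefficients and uniform remainders. The proof of \eqref{eq:shift} uses nothing else. So \eqref{eq:shift} and Proposition~\ref{prop:join} show that the coefficients are continuous.
\end{proof}

\paragraph{Loops and the Helffer-Nourrigat cone:}
Fix $M\ge r$ and sequences $y_k\to x_0$, $t_k\to0^+$. Limits in $k$ are taken along a fixed non-principal ultrafilter. A \emph{lift} of $g\in G_M$ is a sequence of horizontal curves $c_k$ from $y_k$, defined for large $k$, such that
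\[
|c_k|=O(t_k),\qquad\delta_{1/t_k}S(c_k)\to g.
\]
Every $g$ has a lift with $S(c_k)=\delta_{t_k}g$ and $|c_k|\le2t_k|g|$. Conversely, every sequence of curves from $y_k$ of size $O(t_k)$ is a lift of some $g$.

The elements which have a lift consisting of closed loops form a subgroup $H$ of $G_M$. Let $\h$ be the Lie algebra of its closure.

\begin{prop}\label{prop:cone}
One has $(\Ad_g\h)^\perp\subseteq\Gamma_{x_0}$ for every $g\in G_M$.
\end{prop}
\begin{proof}
We use the following consequence of \eqref{eq:E} and Proposition~\ref{prop:join}, valid in $G_M$ and in $G_r$.
\begin{itemize}
\item[$(*)$] If $|g|=O(s)$ and $E_y(g)-y=O(s^{r+\alpha})$ with $s$ small, then there is a loop $cc'$ at $y$ with
\[
S(c)=g,\quad|c|\le2|g|,\quad|c'|=O(s^{1+\alpha/r}),\quad\|\log S(c')\|=O(s^{r+\alpha}).
\]
\end{itemize}

For smooth vector fields, a vector field which vanishes at $y$ has a flow which fixes $y$. The next lemma replaces this fact.

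\begin{lem}\label{lem:loop}
Let $Y\in\g_r$ satisfy $\|Y\|\le1$ and $\lambda_y(\delta_tY)=0$, with $y$ near $x_0$ and $t$ small. There is a loop at $y$ of size $O(t)$ whose signature in $G_r$ is $\delta_t\exp(Y+O(t^\alpha))$.
\end{lem}
\begin{proof}
We start from a very small loop and double it repeatedly. Put $s_j=2^{-j/r}t$. There is $C_1$ such that $|\delta_t\exp(2^{-j}Z)|\le C_1s_j$ for all $j\ge0$ and $\|Z\|\le2$. By \eqref{eq:E}, there is $C_2\ge1$ such that every loop $\ell$ at $y$ with $|\ell|\le6C_1s$, $s$ small, satisfies $|E_y(S(\ell))-y|\le C_2s^{r+\alpha}$. We construct by descending induction $Z_j\in\g_r$ with $\|Z_j\|\le2$ such that $g_j=\delta_t\exp(2^{-j}Z_j)$ satisfies
\begin{equation}\label{eq:almostloop}
|E_y(g_j)-y|\le C_2s_j^{r+\alpha}.
\end{equation}
For $J$ large we can take $Z_J=Y$. Indeed, the left side is then $O(4^{-J})$ by \eqref{eq:E}, whereas $s_J^{r+\alpha}=2^{-J(1+\alpha/r)}t^{r+\alpha}$.

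Given $Z_j$ with $j\ge0$, $(*)$ provides a loop $\ell_j$ with signature $g_j\exp W$, where $\|W\|=O(s_j^{r+\alpha})$. Its size is at most $3C_1s_j$ if $t$ is small. We have
\[
\|\delta_{1/t}W\|\le t^{-r}\|W\|=O(2^{-j}2^{-j\alpha/r}t^\alpha).
\]
By the Baker-Campbell-Hausdorff formula, $S(\ell_j)=\delta_t\exp(2^{-j}Z_{j-1})$ with $\|Z_{j-1}-Z_j\|=O(2^{-j\alpha/r}t^\alpha)$. These increments have sum $O(t^\alpha)$, uniformly in $J$, so $\|Z_{j-1}\|\le2$. The loop $\ell_j\ell_j$ has signature $g_{j-1}$ and size at most $6C_1s_j$, which gives \eqref{eq:almostloop} for $j-1$. The loop $\ell_0$ has the required properties.
\end{proof}

Let $\mathfrak k\subseteq\g_M$ be the limit of $\ker(\lambda_{y_k}\circ\delta_{t_k})$ in the Grassmannian. Each element of $\mathfrak k^\perp$ is a limit of functionals $\xi_k\circ\lambda_{y_k}\circ\delta_{t_k}$, so $\mathfrak k^\perp\subseteq\Gamma_{x_0}$.

If $g$ is in the kernel of $G_M\to G_r$, then $E_{y_k}(\delta_{t_k}g)=y_k$, and $(*)$ with $s=t_k$ shows that $g\in H$. If $Y\in\mathfrak k$ and $\|Y\|<1$, then Lemma~\ref{lem:loop} gives an element of $H$ with the same image in $G_r$ as $\exp Y$. Hence $\exp Y\in H$. It follows that $\mathfrak k\subseteq\h$, and so $\h^\perp\subseteq\Gamma_{x_0}$.

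Finally, let $(c_k)$ be a lift of $g^{-1}$. Conjugation by $c_k$ is a correspondence between loops at $y_k$ and loops at $c_k(1)$. So the group attached to the sequences $c_k(1)\to x_0$ and $t_k$ is $gHg^{-1}$. The inclusion just proved, applied to these sequences, is $(\Ad_g\h)^\perp\subseteq\Gamma_{x_0}$.
\end{proof}

\paragraph{Improvement of regularity:}
All the results of the introduction are deduced from the following theorem.

\begin{theorem}\label{thm:main}
Suppose that $x\in\Lambda^\tau$ with $\tau>r$, and that $\lambda_{x_0}$ is onto. Let $m<\sigma<\sigma'$. Let $u\in\Lambda^\sigma$ and $a\in\Lambda^{\sigma'-m}$ satisfy
\[
F\big(a,(X^\gamma u)_{|\gamma|\le m}\big)=0,
\]
where $F$ is smooth and the principal part $P$ satisfies Rockland's condition at $x_0$. Suppose that one of the following holds:
\begin{enumerate}
\item $\sigma'\le\tau\min(1,\sigma/r)$.
\item $\tau=\sigma$, $\sigma'\le\sigma+1$, $du(x_0)=0$, and $X_j=b_j(x,(X^\gamma u)_{|\gamma|\le w_j})$ with $b_j$ smooth.
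\end{enumerate}
Then $u\in\Lambda^{\sigma'}$ near $x_0$.
\end{theorem}
In the second case, $u$ is $C^1$ near $x_0$ by Corollary~\ref{cor:embed}.2, so the condition on $du$ makes sense.

\begin{proof}
Put $N=\lfloor\sigma'\rfloor$ and $\epsilon=\sigma-\lfloor\sigma\rfloor$. Fix integers $L\ge\sigma'/\epsilon$ and $M\ge\max(NL+r,\tau)$. Write $\omega(y,t)=\omega_N(u;y,t)$, for $y$ near $x_0$ and $t$ at most some small $t_*$. We know that $\omega(y,t)=O(t^\sigma)$. Suppose that the conclusion is false. By Corollary~\ref{cor:embed}.3, $t^{-\sigma'}\omega(y,t)$ is then unbounded as $y$ ranges over any neighbourhood of $x_0$.

\begin{lem}\label{lem:select}
There are $y_k\to x_0$ and $t_k\to0$ such that $\omega_k:=\omega(y_k,t_k)$ satisfies $t_k^{\sigma'}=o(\omega_k)$, and a constant $C$ with the following property. For every $R$ and all large $k$,
\begin{equation}\label{eq:select}
\omega(z,st_k)\le C\omega_k\max(s^\sigma,s^{\sigma'})\qquad\text{if }|z-y_k|\le Rt_k\text{ and }s\le R.
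\end{equation}
\end{lem}
\begin{proof}
Put $d_k(y)=\max(0,\frac1k-|y-x_0|)$ and $W_\mu(t)=t^\sigma\max(t,\mu)^{\sigma'-\sigma}$. The supremum of
\[
d_k(y)^{\sigma'}\omega(y,t)/W_\mu(t)
\]
over $y$ and $t\le t_*$ is finite for $\mu>0$, and tends to infinity as $\mu\to0$. Choose $\mu$ so that it exceeds $2k$, and choose $(y_k,t_k)$ where at least half of it is attained. Then $d_k(y_k)^{\sigma'}\omega_k\ge kt_k^{\sigma'}$. Since $\omega_k$ is bounded and $d_k\le1/k$, this gives $t_k^{\sigma'}=o(\omega_k)$ and $t_k=o(d_k(y_k))$. If $|z-y_k|\le d_k(y_k)/2$, then
\[
\omega(z,st_k)\le2^{1+\sigma'}\omega_k\,W_\mu(st_k)/W_\mu(t_k),
\]
and the last quotient is at most $\max(s^\sigma,s^{\sigma'})$.
\end{proof}

Let $p_k\in\cP_N$ attain the minimum which defines $\omega_k$. For curves $c$ from $y_k$ and $|\gamma|<\sigma$, put
\[
v_k^\gamma(c)=\frac{t_k^{|\gamma|}}{\omega_k}\Big(X^\gamma u(c(1))-(Y^\gamma p_k)(c)\Big),
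\]
and write $v_k$ when $\gamma$ is the empty word.

\begin{lem}\label{lem:bounds}
Let $R\ge1$ and let $k$ be large. If $c$ starts at $y_k$, $c'$ starts at $c(1)$, $|c|\le Rt_k$ and $|c'|\le t_k$, then
\begin{gather}
|v_k(c)|\le CR^{\sigma'},\qquad|v_k^\gamma(c)|\le C_R,\label{eq:growth}\\
\Big|v_k(cc')-\sum_{|\gamma|<\sigma}v_k^\gamma(c)\,t_k^{-|\gamma|}S^\gamma(c')\Big|\le C_R\big(|c'|/t_k\big)^\sigma.\label{eq:taylor}
\end{gather}
Here $C$ does not depend on $R$, and neither constant depends on $k$.
\end{lem}
\begin{proof}
Let $p^j$ attain $\omega(y_k,2^jt_k)$, with $p^0=p_k$. By \eqref{eq:select}, $p^{j+1}-p^j=O(\omega_k2^{j\sigma'})$ on curves of size $\le2^jt_k$. By \eqref{eq:norms}, this difference is $O(\omega_k2^{j\sigma'}2^{(J-j)N})$ on curves of size $\le2^Jt_k$, for $j<J$. Since $\sigma'>N$, the sum over $j<J$ is $O(\omega_k2^{J\sigma'})$. This gives the first bound.

Now apply Lemma~\ref{lem:marchaud} at $z=c(1)$ to $f(c')=u(c'(1))-p_k(cc')$, with $t=t_k$ and $A=C_R\omega_kt_k^{-\sigma}$. Its hypotheses hold by the first bound and \eqref{eq:select}. By uniqueness of Taylor polynomials, the coefficients $T_\gamma$ are $X^\gamma u(z)-(Y^\gamma p_k)(c)$. This gives the other two bounds.
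\end{proof}

\begin{lem}\label{lem:linearize}
Let $\ell<\sigma$ be an integer, $b\in\Lambda^{\sigma'-\ell}$ and $J=(b,(X^\gamma u)_{|\gamma|\le\ell})$. For every smooth $\Phi$, there are $q_k\in\cP_{NL}$ such that
\[
\Phi(J(c(1)))=q_k(c)+\frac{\omega_k}{t_k^\ell}\Big(\sum_{|\gamma|=\ell}\partial_\gamma\Phi(J(x_0))\,v_k^\gamma(c)+o(1)\Big),
\]
uniformly over curves from $y_k$ of size $\le Rt_k$, for each $R$.
\end{lem}
\begin{proof}
Let $Q_k=(T_{y_k}b,(Y^\gamma p_k)_{|\gamma|\le\ell})$, a polynomial of degree $\le N$. Then
\[
J(c(1))-Q_k(c)=\Big(O(t_k^{\sigma'-\ell}),\ \big(\omega_kt_k^{-|\gamma|}v_k^\gamma(c)\big)_{|\gamma|\le\ell}\Big).
\]
By \eqref{eq:growth} and $\omega_k=O(t_k^\sigma)$, this difference is $O(t_k^\epsilon)$. By Proposition~\ref{prop:calculus}.1, so is $J(c(1))-J(y_k)$. Since $J(y_k)\to J(x_0)$ and $t_k^{\sigma'}=o(\omega_k)$, the mean value theorem gives the formula with $\Phi(Q_k(c))$ in place of $q_k(c)$. Finally, replace $\Phi$ in this term by its Taylor polynomial of order $L$ at $J(y_k)$. The error is $O(t_k^{L\epsilon})=o(\omega_k)$.
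\end{proof}

\begin{lem}\label{lem:descent}
If $(c_k)$ is a lift of $g\in G_M$, then $v(g):=\lim v_k(c_k)$ depends only on $g$.
\end{lem}
\begin{proof}
Let $(c_k')$ be another lift of $g$. By appending to $c_k'$ a curve of size $o(t_k)$, we can arrange that $S(c_k')=S(c_k)$. By \eqref{eq:growth} and \eqref{eq:taylor}, this does not change $\lim v_k(c_k')$. Now $p_k(c_k)=p_k(c_k')$, so it remains to prove that
\begin{equation}\label{eq:holonomy}
u(c_k(1))-u(c_k'(1))=o(\omega_k).
\end{equation}

In the first case of the theorem, $c_k(1)-c_k'(1)=O(t_k^\tau)$, because $x\in\Lambda^\tau$ and $M\ge\tau$. By Corollary~\ref{cor:embed}.1, the left side of \eqref{eq:holonomy} is $O(t_k^{\tau\min(1,\sigma/r)})=O(t_k^{\sigma'})=o(\omega_k)$.

In the second case, apply Lemma~\ref{lem:linearize} with $\Phi=b_j$, $b=x$ and $\ell=w_j$. This is allowed because $w_j\le r<\sigma$ and $\sigma'-w_j\le\sigma$. For any curve $c$ from $y_k$ of size $O(t_k)$, it shows that $X_j(c(s))$ is a fixed element of $\cP_{NL}$ evaluated on $c|_{[0,s]}$, up to $O(\omega_kt_k^{-w_j})$. By \eqref{eq:endpoint}, $c(1)$ is then a fixed element of $\cP_{NL+r}$ evaluated on $c$, up to $O(\omega_k)$. Since $M\ge NL+r$, we get $c_k(1)-c_k'(1)=O(\omega_k)$. As $du$ is continuous and vanishes at $x_0$, \eqref{eq:holonomy} follows.
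\end{proof}

We now check that $v$ satisfies the hypotheses of Proposition~\ref{prop:liouville}. By \eqref{eq:growth}, $|v(g)|\le C(1+|g|)^{\sigma'}$. Let $(c_k)$ be a lift of $g$ and $v^\gamma(g)=\lim v_k^\gamma(c_k)$. Passing to the limit in \eqref{eq:taylor} gives
\begin{equation}\label{eq:limit-taylor}
v(gg')=\sum_{|\gamma|<\sigma}v^\gamma(g)S^\gamma(g')+O(|g'|^\sigma),\qquad|g'|\le1/2 .
\end{equation}
So $v^\gamma(g)$ does not depend on the lift. Taking lifts of size $\le2t_k|g|$, we see that the $v^\gamma$ are locally bounded and that \eqref{eq:limit-taylor} is locally uniform in $g$. In particular $v$ is continuous.

Let $\phi_s$ be the $L^1$-normalized dilates of some $\phi\in C_c^\infty(G_M)$ with integral $1$, and put
\[
v_{(s)}(g)=\int v(g')\phi_s(g^{-1}g')\,dg'.
\]
Inserting \eqref{eq:limit-taylor} gives $Y^\gamma v_{(s)}=v^\gamma+O(s+s^{\sigma-|\gamma|})$ locally uniformly. Hence $Y^\gamma v=v^\gamma$ as distributions.

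Apply Lemma~\ref{lem:linearize} with $\Phi=F$, $b=a$ and $\ell=m$. The left side vanishes. So the polynomials $t_k^m\omega_k^{-1}q_k\circ\delta_{t_k}$, which have degree $\le NL$, are uniformly bounded on the unit ball of $G_M$. Their limit is a polynomial, and by the same lemma it equals $-Pv$.

Next let $h\in H$, with a lift $(\ell_k)$ consisting of loops. If $c$ starts at $y_k$ and $S(c)=\delta_{t_k}g$, then $\ell_kc$ and $c$ have the same end point. Therefore
\[
v_k(\ell_kc)-v_k(c)=\omega_k^{-1}\Big(p_k(\delta_{t_k}g)-p_k\big(S(\ell_k)\,\delta_{t_k}g\big)\Big).
\]
The right side is a polynomial in $g$ of degree $\le N$. By \eqref{eq:growth}, it is uniformly bounded on the unit ball. In the limit, $v(h\,\cdot)-v$ is a polynomial of degree $\le N$. By continuity of $v$, this remains true for $h$ in the closure of $H$, hence for $h\in\exp\h$.

By Propositions~\ref{prop:cone} and \ref{prop:liouville}, $v$ is a polynomial. Its growth forces its degree to be at most $N$, so $p_k+\omega_k\,v\circ\delta_{1/t_k}\in\cP_N$. By the definition of $\omega_k$ as a minimum, there are curves $c_k$ from $y_k$ with $|c_k|\le t_k$ and
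\[
\big|v_k(c_k)-v(\delta_{1/t_k}S(c_k))\big|\ge1/2 .
\]
These curves form a lift of some $g$, and both terms tend to $v(g)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The first case of Theorem~\ref{thm:main} takes us from any exponent $\sigma_1\in[\sigma_0,\sigma)$ to any larger non-integer exponent which is at most $\min(\sigma,\sigma_1\tau/r)$. Since $\tau/r>1$, finitely many steps lead from $\sigma_0$ to $\sigma$.
\end{proof}

For smooth vector fields, Rockland's condition is necessary for maximal hypoellipticity \cite{HN85}. We have not proved a converse in the rough case.

\begin{ques}
Suppose only that $x\in\Lambda^\tau$ with $\tau>\max(m,r)$. Does the conclusion of Theorem~\ref{thm:C}, for a linear operator and all right sides, imply Rockland's condition?
\end{ques}

\section{Nonlinear equations}

\paragraph{Equations written with the vector fields:}
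\begin{proof}[Proof of Theorem~\ref{thm:B}]
We first show that $x\in\Lambda^{\sigma+\kappa}$. By Proposition~\ref{prop:calculus}.3, $x\in\Lambda^{\sigma-\lfloor\sigma\rfloor}$. Suppose that $x\in\Lambda^{\tau}$ with $\tau+1\le\sigma+\kappa$. The derivatives of $u$ which occur in $b_j$ belong to $\Lambda^{\sigma+\kappa-w_j}$. So $X_j\in\Lambda^{\tau+1-w_j}$ whenever $w_j<\tau+1$, and Proposition~\ref{prop:calculus}.3 gives $x\in\Lambda^{\tau+1}$. The claim follows by induction.

Now apply Theorem~\ref{thm:main} with $a=x$ and $\tau=\sigma+\kappa>r$. If $\kappa\ge1$, its first case gives $u\in\Lambda^{\sigma'}$ near $x_0$ for every non-integer
\[
\sigma'\le\sigma+\min\Big(1,\ \frac{\sigma(\sigma+\kappa-r)}{r}\Big).
\]
If $\kappa=0$, its second case gives this for every non-integer $\sigma'\le\sigma+1$. The gain is positive and does not decrease when $\sigma$ increases. The principal part and the cone do not change from one step to the next. So for every $\sigma$, both $u$ and $x$ belong to $\Lambda^\sigma$ near $x_0$. We conclude by Corollary~\ref{cor:embed}.2.
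\end{proof}

\begin{exs}
In each example $\pi(P)$ is injective for all non-trivial irreducible $\pi$, so the cone need not be computed.
\begin{enumerate}
\item Let $\Sigma$ be a real hypersurface of class $C^{2,\alpha}$ in a complex Euclidean space, whose Levi form is nowhere zero. Suppose that its Levi eigenvalues satisfy $f(\mu_1,\mu_2,\dots)=\psi$. Here $f$ is smooth and symmetric with positive partial derivatives at these eigenvalues, and $\psi$ is a smooth function of the point and the unit normal. Then $\Sigma$ is smooth. For the trace and the determinant, compare \cite{Cit96,CM01,ML04}.

To see this, choose unitary coordinates $(z,t+is)$ centred at a point of $\Sigma$, in which $\Sigma=\{s=u(z,t)\}$ and $du(x_0)=0$. Let the $X_a$, all of weight $1$, be the real and imaginary parts of the vector fields $Z_j=\partial_{z_j}+\zeta_j\partial_t$ which kill $t-iu$. They are $C^{1,\alpha}$, and $\zeta_j=iZ_ju$. So they have the form \eqref{eq:intrinsic} with $\kappa=0$. One has
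\[
[Z_j,\bar Z_l]=-iL_{jl}\partial_t,\qquad L_{jl}=(Z_j\bar Z_l+\bar Z_lZ_j)u.
\]
Up to orientation, the Levi eigenvalues are those of $ALA^*$, where the invertible matrix $A$ is a smooth function of $du$. Some entry $L_{jl}(x_0)$ is non-zero, so H\"ormander's condition holds with $r=2$. Moreover,
\[
\partial_tu=\mathrm{Re}\big(i[Z_j,\bar Z_l]u/L_{jl}\big),\qquad\partial_{z_j}u=Z_ju-\zeta_j\partial_tu.
\]
So $du$ is a smooth function of the $X^\gamma u$ with $|\gamma|\le2$, and the equation has the form \eqref{eq:intrinsic} with $m=2$. Since $du(x_0)=0$, its principal part is
\[
P=\sum g^{ab}Y_aY_b+\sum c^{ab}[Y_a,Y_b],
\]
with $g$ real, symmetric and definite, and $c$ real. If $\pi(P)\xi=0$, then the real part of $\langle\xi,\pi(P)\xi\rangle$ shows that all the $\pi(Y_a)\xi$ vanish, so $\xi=0$. Theorem~\ref{thm:B} now applies at each point of $\Sigma$.

\item On $\R^3$ with coordinates $(t,z,y)$, consider
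\[
\partial_tu+u\,\partial_zu+(-1)^k\partial_y^{2k}u=f,
\]
with $f$ smooth. Take $X_1=\partial_y$ of weight $1$ and $X_2=\partial_t+u\partial_z$ of weight $2k$, so that $m=\kappa=2k$. The principal part is $Y_2+(-1)^kY_1^{2k}$, which is injective by the same argument as above. The $j$-fold bracket of $X_1$ with $X_2$ is $(\partial_y^ju)\partial_z$ and has weight $2k+j$. So a solution in $\Lambda^\sigma$, $\sigma>2k$, is smooth on the open set where $\partial_y^ju\ne0$ for some $1\le j<\sigma$. The case $k=j=1$ was studied in \cite{CPP01}. Some such condition is needed, since solutions of Burgers' equation which do not depend on $y$ need not be smooth.

\item Positivity plays no role in Theorem~\ref{thm:B}. Take $X_1=\partial_y$ and $X_2=\partial_z+u\partial_t$, both of weight $1$, and consider
\[
(X_1^2+X_2^2)^2u+\mu\,[X_1,X_2]^2u=f,
\]
where $\mu$ and $f$ are smooth real functions of $x$ and the $X^\gamma u$ with $|\gamma|\le3$. Here $r=2$, $\kappa=1$, and $G_2$ is the Heisenberg group. The principal part is non-zero on non-trivial characters. In the Schr\"odinger representations, its eigenvalues are positive multiples of $(2j+1)^2-\mu$, $j\ge0$. So a solution in $\Lambda^{4+\alpha}$ is smooth where $X_1u\ne0$ and $\mu\notin\{1,9,25,\dots\}$.
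\end{enumerate}
\end{exs}

\paragraph{Arbitrary equations:}
We write $j^Ku$ for the collection of the Euclidean derivatives of $u$ of order $\le K$. We write $\partial^\beta D_u$ for the operator obtained from $D_u$ by applying $\partial^\beta$ to its coefficients.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix $\sigma=r(m+2)+\frac12$. Functions of class $C^{r(m+2)+1}$ belong to $\Lambda^\sigma$. By hypothesis, $x$, $j^{2m}u$, and the derivatives of order $\le2m$ of the $a_\gamma$ and the $X_j$ therefore belong to $\Lambda^\sigma$. We show by induction that $j^Ku\in\Lambda^\sigma$ for every $K$, with this fixed $\sigma$.

Let $K>2m$ and suppose that $j^{K-1}u\in\Lambda^\sigma$. By Corollary~\ref{cor:embed}.2, $j^{K-1}u$ is $C^{m+2}$. So $V=(\partial^\beta u)_{|\beta|=K}$ is $C^{m+1}$ and belongs to $\Lambda^{m+1/2}$, and we may differentiate \eqref{eq:general} $K$ times.

\begin{lem}\label{lem:faa}
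For $|\beta|=K$, there is a smooth function $\Psi_\beta$ such that
\[
D_u\partial^\beta u+\sum_{\substack{\beta'\le\beta\\1\le|\beta'|\le m}}\binom{\beta}{\beta'}(\partial^{\beta'}D_u)\,\partial^{\beta-\beta'}u=\Psi_\beta(x,j^{K-1}u).
\]
\end{lem}
\begin{proof}
Put $J=(x,j^mu)$. By Fa\`a di Bruno's formula, $\partial^\beta(F(J))$ is the sum of the terms $F^{(l)}(J)(\partial_{B_1}J,\dots,\partial_{B_l}J)$ over the partitions of the $K$ differentiations into blocks $B_1,\dots,B_l$. If every block has fewer than $K-m$ elements, the term is a smooth function of $(x,j^{K-1}u)$. Otherwise exactly one block $B$ has at least $K-m$ elements, because $K>2m$. Summing over the partitions of its complement $B^c$ gives $\partial_{B^c}(F'(J))\,\partial_BJ$. Since $B$ has at least two elements, $\partial_Bx=0$, so this equals $(\partial_{B^c}D_u)\partial_Bu$.
\end{proof}

\begin{lem}\label{lem:order}
If $1\le|\beta'|\le m$, then $\partial^{\beta'}D_u$ is a sum of terms $c\,X^\gamma\partial^\nu$ with $c\in\Lambda^\sigma$, $|\nu|\le|\beta'|$ and $|\gamma|\le m$, where $|\gamma|<m$ if $\nu\ne0$.
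\end{lem}
\begin{proof}
The operator $\partial^{\beta'}D_u$ is an iterated commutator of $D_u=\sum a_\gamma X^\gamma$ with the $\partial_i$. By Leibniz's rule, it is a sum of products in which $a_\gamma$ may be differentiated, and at most $|\beta'|$ of the factors $X_j$ are replaced by derivatives of $X_j$. If no factor is replaced, the term has $\nu=0$. Otherwise the remaining factors $X_j$ have total weight $<m$. Expand the replaced factors in the $\partial_i$, then move functions to the left and the $\partial_i$ to the right. Since $[\partial_i,X_j]$ is a combination of the $\partial_l$, this increases neither the number of Euclidean derivatives nor the weight of the factors $X_j$. The coefficients obtained are polynomials in the derivatives of order $\le2m$ of the $a_\gamma$ and the $X_j$.
\end{proof}

Insert Lemma~\ref{lem:order} in Lemma~\ref{lem:faa}. A term $c\,X^\gamma\partial^{\beta-\beta'+\nu}u$ with $|\nu|<|\beta'|$ belongs to $\Lambda^{\sigma-m}$ by the induction hypothesis. A term with $|\nu|=|\beta'|$ involves a component of $V$ and has $|\gamma|<m$. So $V$ solves a linear system
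\[
D_uV+\sum_{|\gamma|<m}c_\gamma X^\gamma V=f,\qquad c_\gamma,f\in\Lambda^{\sigma-m}.
\]
Its principal part is a direct sum of copies of that of $D_u$. Theorem~\ref{thm:C} with $\tau=\sigma$, applied at each point of $\Omega$, gives $V\in\Lambda^\sigma$. This completes the induction, so $u$ is of class $C^K$ for every $K$.
\end{proof}

\begin{rem}
The two proofs of this section use Section 1 in different ways. In Theorem~\ref{thm:B}, the vector fields improve together with $u$, and the exponent $\sigma$ increases. In Theorem~\ref{thm:A}, the vector fields never improve and $\sigma$ stays fixed. The gain comes from applying Theorem~\ref{thm:C} to higher and higher Euclidean derivatives of $u$. This is why Theorem~\ref{thm:A} needs no relation between the $X_j$ and $u$. It is also why it asks for $(r+2)(m+2)$ derivatives, a number which we do not claim to be optimal.
\end{rem}

\end{document}
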